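\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\SL}{\mathcal S}
\newcommand{\G}{\mathcal G}
\newcommand{\dt}{\partial_\tau}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title[First-order convergence of the immersed boundary method]{First-order convergence of the immersed boundary method for an elastic membrane in a Navier--Stokes fluid}
\author{Claude}
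\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves that Peskin's immersed boundary method is first-order accurate for a closed elastic membrane moving in a periodic Navier--Stokes fluid, in two and three space dimensions. The scheme is fully discrete, the width of the delta function tends to zero with the grid, and the elastic law may be nonlinear. Because the velocity has a kink on the membrane, the energy norm only yields the order $1/2$. We couple the energy estimate to an estimate of the membrane error in a Sobolev space of fractional order. As long as the exact solution is smooth on both sides of the membrane, the errors of the velocity and of the position are then $O(h)$ in $L^1$, uniformly in time and without logarithmic loss.
\end{abstract}

\maketitle

\section{Introduction}
In this paper, we prove first-order error bounds for the immersed boundary (IB) method of Peskin \cite{Pes72,Pes02}. A massless elastic membrane $\Gamma(t)=X(\Sigma,t)$ is immersed in an incompressible fluid that fills the torus $\Omega=(\R/\mathbb Z)^d$, $d\in\{2,3\}$. Fluid and membrane obey the coupled bulk--surface system
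\begin{subequations}\label{eq:model}
\begin{align}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla\pi&=\int_\Sigma F(\theta,t)\,\delta(x-X(\theta,t))\,d\theta,\qquad \nabla\cdot u=0,\\
\partial_tX&=u(X,t),\\
F&=-\frac{\delta}{\delta X}\int_\Sigma W(\nabla X).
\end{align}
\end{subequations}
Here $u$ is the velocity, $\pi$ the pressure, $\Sigma$ a closed reference hypersurface and $W$ the stored energy. Density and viscosity are set to one. The IB method solves the fluid equations on a Cartesian grid of width $h$, represents the membrane by moving markers, and replaces $\delta$ by a function $\delta_h$ supported on a few cells.

For thin membranes the method has long been observed to be first-order accurate \cite{LP00,GP05}. Proofs of this order concern simplified problems. Beyer and LeVeque \cite{BL92} treated a one-dimensional model. Mori \cite{Mor08} estimated the velocity for the stationary two-dimensional Stokes problem with a prescribed force, and applied the result to a small-amplitude dynamic model; see \cite{LM12,LM14,SS16} for further stationary results. Tong \cite{Ton21} obtained first order for a mollified Hookean string in two-dimensional Stokes flow. There is no grid in that work, and it requires either a priori bounds on the mollified solution or a Fourier truncation. Milewski and Peskin \cite{MP25} proved convergence for one particle in a Navier--Stokes fluid with a delta function of fixed width, and they record the coupled problem with singular force as unsolved. The recent results \cite{BGV25,FLO26} on moving interfaces concern finite element methods that resolve the interface sharply. The question addressed here is whether the IB method itself attains first order for the full problem \eqref{eq:model}.

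The main obstacle is the kink of $u$ on $\Gamma(t)$. It limits the order in the energy norm to $1/2$. Moreover, if the computed membrane is displaced by $e$, the two velocity gradients differ by $O(1)$ between the two membranes. The estimate for the \emph{squared} energy error therefore contains $\|e\|_{L^1}$ to the \emph{first} power, and does not close. The same difficulty arises in the weak--strong uniqueness theory of Fischer and Hensel \cite{FH20}, who remove it by a compensating vector field. The exact membrane is smoothed by a parabolic mechanism \cite{LT19,MRS19}, but $\delta_h$ suppresses this mechanism below the grid scale \cite{Ton21}.

Like Li \cite{Li25}, we use a surface norm of fractional order. For a bulk--surface model of tumour growth, neither $L^2(\Gamma)$ nor $H^1(\Gamma)$ can be paired with the bulk energy space. The error analysis is closed there by measuring the surface error in the fractional space that the trace theorem suggests, using fractional product estimates and moving time derivatives onto other factors (the derivative trick, see also \cite{KLL19}). We meet the same alternative. To bound the velocity error in $L^q(\Omega)$, the elastic force has to be tested with traces that have fewer than two derivatives, so $L^q(\Sigma)$ is too weak for $e$. The defects caused by the kink are too rough to give first order in $W^{1,q}(\Sigma)$. We therefore work with the mixed pair $\bigl(L^q(\Omega);H^{1/8,q}(\Sigma)\bigr)$. The quadratic error terms lie only in $L^1$, so we take $q$ close to $1$ and use duality where \cite{Li25} uses Hilbert space estimates. The error in this pair and the square of the energy error control each other linearly, and their sum is $O(h)$.

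The contributions of this paper are the following.
\begin{itemize}
\item \textbf{First-order accuracy of the IB method.} Theorem \ref{thm:main} covers the Navier--Stokes equations in two and three dimensions, explicit and semi-implicit forces, and any fixed ratio of marker spacing to grid width. Nothing is assumed about the numerical solution.
\item \textbf{Test functions without a kink at the markers.} We remove the kink of a divergence-free field in a layer of variable width, whose volume is linear in the error (Lemmas \ref{lem:cutoff} and \ref{lem:test}).
\item \textbf{A derivative trick for clustered markers.} In three dimensions the energy bound allows $O(h^{-1})$ markers to gather in one cell. Their contribution is shown to be the time derivative of a negligible quantity, up to admissible errors (Lemma \ref{lem:kin}).
\end{itemize}

Section 2 describes the method and states the theorem. Section 3 develops the fractional order estimates and the tools needed to apply them at the markers. Section 4 contains the consistency and stability analysis.

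\section{The immersed boundary method}

\subsection{Basic notions and notations}
Let $\Sigma\subset\R^d$ be a smooth closed connected hypersurface. For functions on $\Sigma$, $\nabla$ is the tangential Jacobian and $\la\cdot,\cdot\ra$ the $L^2$ pairing. The pairing on $\Omega$ is $(\cdot,\cdot)$. Balls in $\Omega$ and geodesic balls in $\Sigma$ are written $B(\cdot,r)$, and $\|\cdot\|_r$ is the $L^r$ norm. We make two assumptions.
\begin{itemize}
\item[(A1)] The map $X:\Sigma\times[0,T]\to\R^d$ is smooth, and each $X(\cdot,t)$ induces an embedding into $\Omega$ whose image $\Gamma(t)$ divides $\Omega$ into two open sets $\Omega^\pm(t)$. The velocity $u$ is continuous, and smooth up to the boundary in each of the two space-time regions.
\item[(A2)] The function $W:\R^{d\times d}\to\R$ is smooth with bounded second and third derivatives. With $\sigma=DW$ there is $c>0$ such that
\[
\mathcal R(P,Q):=W(P+Q)-W(P)-\sigma(P):Q\ge c|Q|^2
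\]
for all $Q$ and all $P$ in a neighbourhood of the range of $\nabla X$.
\end{itemize}
The Hookean law $W=\frac12|P|^2$ satisfies (A2). So does the smoothed spring with rest length $r_0$, given by $W=\frac12|P|^2-r_0(\epsilon^2+|P|^2)^{1/2}$ with $\epsilon>0$, when $|\nabla X|>r_0$.

Let $\rho(x,t)$ be the signed distance to $\Gamma(t)$, positive in $\Omega^+(t)$. It is smooth in a tube of fixed width. We extend $X$ smoothly a little beyond $T$.

\subsection{The weak formulation}
The force and the momentum equation are understood as
\begin{align}
\la F,b\ra&=-\la\sigma(\nabla X),\nabla b\ra,\label{eq:F}\\
(\partial_tu+u\cdot\nabla u,z)+(\nabla u,\nabla z)&=\la F,z\circ X\ra,\label{eq:weak}
\end{align}
for all $b\in H^1(\Sigma)^d$ and all divergence-free $z\in H^1(\Omega)^d$.

\subsection{Immersed boundary discretization}
\subsubsection{Grid and markers}
Let $\Omega_h=h\mathbb Z^d/\mathbb Z^d$ with $1/h\in\mathbb N$. The product $(\cdot,\cdot)_h$ and the norms of grid functions carry the weight $h^d$. We write $\nabla_h=(D_i^+)_i$ for the forward differences, $D^0$ for the central differences and $\Delta_h$ for the $(2d+1)$-point Laplacian. We set $\|w\|_{H^1}^2=\|w\|_2^2+\|\nabla_hw\|_2^2$ and
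\[
V_h=\{w:\Omega_h\to\R^d:\ D^0\cdot w=0\},\qquad
N_h(a,b)=\tfrac12\sum_i\bigl(a_iD^0_ib+D^0_i(a_ib)\bigr).
\]
For $a\in V_h$ and conjugate exponents $r,r'$, summation by parts gives
\begin{equation}\label{eq:conv}
(N_h(a,b),c)_h=-(N_h(a,c),b)_h,\qquad |(N_h(a,b),c)_h|\le C\|a\|_r\|b\|_{r'}\|\nabla_hc\|_\infty .
\end{equation}
Indeed, since $D^0\cdot a=0$, the field $N_h(a,c)$ is a sum of products of values of $a$ and difference quotients of $c$.

Let $\delta_h(x)=h^{-d}\prod_i\varphi(x_i/h)$, where $\varphi$ is bounded, has compact support, and satisfies
\[
\sum_{k\in\mathbb Z}\varphi(r-k)=1,\qquad \sum_{k\in\mathbb Z}(r-k)\varphi(r-k)=0\qquad(r\in\R).
\]
Peskin's four-point function \cite{Pes02} is an example. The interpolation
\[
Jw(y)=h^d\sum_{x\in h\mathbb Z^d}w(x)\,\delta_h(x-y)
\]
is local, bounded, and exact for affine functions.

Let $\Sigma_h$ be a shape-regular, quasi-uniform triangulation with vertices $\theta_j\in\Sigma$, whose mesh width lies between two fixed multiples of $h$. We lift its piecewise linear functions to $\Sigma$ by the closest point projection, which is assumed to be bijective, and obtain a space $S_h$ with nodal basis $\psi_j$ and interpolation $I_h$. With $m_j=\int_\Sigma\psi_j$, the sum $\sum_jm_j|b_j|^r$ is comparable to $\|b\|_r^r$ on $S_h$. The discrete energy is
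\[
E_h(Y)=\int_{\Sigma_h}W(\nabla_{\Sigma_h}Y)=\int_\Sigma W_h(\nabla Y),\qquad W_h(P)=\mu_hW(PB_h),
\]
where the functions $\mu_h,B_h$ on $\Sigma$ satisfy $|\mu_h-1|+|B_h-I|\le Ch$ \cite{Dzi88}. We form $\sigma_h$ and $\mathcal R_h$ from $W_h$ as in (A2).

\subsubsection{The scheme}
Let $t_n=n\tau$, $f^n=f(\cdot,t_n)$ and $\dt f^n=(f^n-f^{n-1})/\tau$. The method computes $u_h^n\in V_h$, a pressure $\pi_h^n$ and $Y^n=\sum_jY_j^n\psi_j$ from
\begin{subequations}\label{eq:scheme}
\begin{align}
\dt u_h^n+N_h(u_h^{n-1},u_h^n)-\Delta_hu_h^n+D^0\pi_h^n&=-\sum_j\frac{\partial E_h}{\partial Y_j}(Y^{n'})\,\delta_h(\cdot-Y_j^{n-1}),\\
\dt Y_j^n&=Ju_h^n(Y_j^{n-1}).
\end{align}
\end{subequations}
The choice $n'=n-1$ is the usual explicit force. The choice $n'=n$ is the semi-implicit force of \cite{NFGK07}. With $J^nw=\sum_jJw(Y_j^{n-1})\psi_j$, the scheme reads $\dt Y^n=J^nu_h^n$ and
\begin{equation}\label{eq:dweak}
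(\dt u_h^n+N_h(u_h^{n-1},u_h^n),z_h)_h+(\nabla_hu_h^n,\nabla_hz_h)_h+\la\sigma_h(\nabla Y^{n'}),\nabla J^nz_h\ra=0
\end{equation}
for all $z_h\in V_h$. If $n'=n-1$, or if $W$ is convex, this is a continuous, strongly monotone equation for $u_h^n$, so it has exactly one solution.

\subsection{Restriction and lifts}
For a continuous field $z$, let $(\Pi z)_i(x)$ be the mean of $z_i$ over the face $\{x+y:\ y_i=0,\ |y_k|\le h\text{ for }k\ne i\}$. By the divergence theorem, $\Pi z\in V_h$ if $\nabla\cdot z=0$.

In the other direction we use divergence-preserving splines, as in \cite{GG24}. Let $\kappa_a=a^{-1}1_{[-a/2,a/2]}$, let $K$ be the $d$-fold tensor product of $\kappa_h*\kappa_h*\kappa_h$, and let $K_i$ be $K$ convolved with $\kappa_{2h}$ in the $i$th variable. Put $(\I w)_i=h^d\sum_xw_i(x)K_i(\cdot-x)$. Since $(\kappa_a*f)'$ is a difference quotient of $f$,
\[
\nabla\cdot\I w=h^d\sum_x(D^0\cdot w)(x)K(\cdot-x),\qquad
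\partial_k(\I w)_i=h^d\sum_xD^+_kw_i(x)K_{ik}(\cdot-x).
\]
The kernels $K_i,K_{ik}$ are nonnegative, have integral one and are supported in $B(0,Ch)$. After multiplication by $h^d$, their grid translates form partitions of unity with Lipschitz constant $C/h$. Hence $\I$ maps $V_h$ to divergence-free fields, $\|\I w\|_{H^1}\le\|w\|_{H^1}$, and
\begin{equation}\label{eq:avg}
(f,\I w)=(\overline f,w)_h,\qquad (S,\nabla\I w)=(\overline S,\nabla_hw)_h.
\end{equation}
Here the bar denotes entrywise weighted means over balls of radius $Ch$. We write $\gamma^nw=(\I w)\circ X^n$. The trace theorem gives
\begin{equation}\label{eq:trace}
\|\gamma^nw\|_4\le C\|w\|_{H^1}.
\end{equation}

\subsection{Main results}
The fractional space $H^{s,r}(\Sigma)$ has the norm $\|(I-\Delta_\Sigma)^{s/2}\cdot\|_r$. We fix the conjugate exponents
\[
p=40,\qquad q=40/39.
\]

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$ and let $(u,X)$ solve \eqref{eq:model} on $[0,T]$, with (A1) and (A2). Start \eqref{eq:scheme} from $u_h^0=\Pi u^0$ and $Y^0=I_hX^0$. Suppose that either
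\begin{itemize}
\item[(i)] $n'=n$, $W$ is convex, and $\tau\le C_\tau h$ for an arbitrary fixed $C_\tau$; or
\item[(ii)] $n'=n-1$ and $\tau\le c_\tau h^{d-1}$, where $c_\tau>0$ is sufficiently small.
\end{itemize}
Then there are $\bar h>0$ and $C$ such that, for $h\le\bar h$ and $t_n\le T$,
\begin{equation}\label{eq:first}
\|u_h^n-u^n\|_{L^q(\Omega_h)}+\|Y^n-X^n\|_{H^{1/8,q}(\Sigma)}\le Ch.
\end{equation}
In particular, both errors are $O(h)$ in $L^1$. Moreover,
\begin{equation}\label{eq:half}
\|u_h^n-u^n\|_2^2+\|\nabla(Y^n-X^n)\|_2^2+\tau\sum_{k=1}^n\|\nabla_h(u_h^k-u^k)\|_2^2\le Ch.
\end{equation}
The constants depend on the exact solution, $T$, $W$, $\varphi$, $C_\tau$ and the mesh constants, but not on $h$, $\tau$ or $n$.
\end{theorem}

\begin{remark}
The bounds \eqref{eq:first} and \eqref{eq:half} are proved together, and each is used in the proof of the other. No smallness of $T$ or of the data is required. The numerical values of the exponents are chosen for convenience.
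\end{remark}

\section{Fractional order estimates theory}
We write $a\ls b$ for $a\le Cb$ with $C$ as in Theorem \ref{thm:main}. We always take $h$ small and $\tau\le C_\tau h$, with $C_\tau=1$ in case (ii). The errors are
\[
w^n=u_h^n-\Pi u^n\in V_h,\qquad e^n=Y^n-I_hX^n,
\]
so that $w^0=0$ and $e^0=0$. They are measured by the nondecreasing sequence
\begin{equation}\label{eq:E}
\E_n=h+\max_{k\le n}\Bigl(\|w^k\|_q+\|e^k\|_{H^{1/8,q}}+\|w^k\|_2^2+\|\nabla e^k\|_2^2\Bigr)+\tau\sum_{k\le n}\|w^k\|_{H^1}^2 .
\end{equation}
In this section $N\ge1$ is fixed with $t_N\le T$, and we assume
\begin{equation}\label{eq:H}
\E_{N-1}\le hL^{1/2},\qquad L=|\log h|.
\end{equation}
We put $s_n=t_{N+1}-t_n$. We also fix a smooth function $\chi_0:\R\to[0,1]$ that vanishes on $[-1,1]$ and equals $1$ outside $(-2,2)$.

\subsection{Fractional order spaces and the dual problems}
The linearized elastic operator $\A(t)$ is defined by $\la e,\A b\ra=\la D^2W(\nabla X)\nabla e,\nabla b\ra$. It has order two, smooth coefficients and, by (A2), a symmetric positive definite principal symbol. Our fractional product estimate is
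\begin{equation}\label{eq:product}
|\la e,\A b\ra|\ls\|e\|_{H^{1/8,q}}\|b\|_{H^{15/8,p}}\ls\|e\|_{H^{1/8,q}}\|b\|_{C^{1,9/10}}.
\end{equation}
The dual problem in the bulk provides this regularity, with an integrable singularity in time. For a grid field let
\[
|z_h|_*=\|z_h\|_\infty+\|\nabla_hz_h\|_\infty+\max_{x\ne x'}\frac{|\nabla_hz_h(x)-\nabla_hz_h(x')|}{|x-x'|^{9/10}}.
\]
The properties of the kernels $K_{ik}$ imply
\begin{equation}\label{eq:star}
\|\I z_h\|_{C^{1,9/10}}\ls|z_h|_*,\qquad |\nabla_hz_h-\nabla\I z_h|\ls h^{9/10}|z_h|_*\quad\text{on }\Omega_h.
\end{equation}

\begin{lemma}[Bulk dual problem]\label{lem:bulk}
Let $\mathbb P_h$ be the orthogonal projection onto $V_h$. For $1\le k\le N$ and every grid field $f$,
\[
|(I-\tau\Delta_h)^{-k}\mathbb P_hf|_*\ls(k\tau)^{-79/80}\|f\|_p.
\]
\end{lemma}
\begin{proof}
The symbol of $\mathbb P_h$ is $I-\omega\otimes\omega/|\omega|^2$ with $\omega=(\sin h\xi_i)_i$, apart from at most $2^d$ modes where $\omega=0$. It satisfies Mikhlin's condition around each zero of $\omega$. By the multiplier theorem and transference \cite{Gra14}, $\mathbb P_h$ is bounded on $L^p(\Omega_h)$ uniformly in $h$.

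The discrete heat semigroup satisfies the standard bounds
\[
\|e^{t\Delta_h}\|_{L^p\to L^\infty}\ls1+t^{-d/(2p)},\qquad \|\nabla_he^{t\Delta_h}\|_{L^\infty\to L^\infty}\ls t^{-1/2}.
\]
Both hold because its kernel is a periodized tensor product of unimodal probability densities of height $O(t^{-1/2})$. We apply the second bound once and twice and interpolate. Since $\frac{19}{20}+\frac{d}{2p}\le\frac{79}{80}$, this gives $|e^{t\Delta_h}f|_*\ls(1+t^{-79/80})\|f\|_p$. Now use
\[
(I-\tau\Delta_h)^{-k}=\frac1{(k-1)!}\int_0^\infty r^{k-1}e^{-r}e^{r\tau\Delta_h}\,dr
\]
and $\int_0^\infty r^{k-1-a}e^{-r}dr\ls k^{-a}(k-1)!$ for $a=79/80$.
\end{proof}

For the dual problem on the surface, let $\SL(t)\zeta=\int_\Sigma U(\cdot-X(\theta,t))\zeta(\theta)\,d\theta$, where $U$ is the mean-free periodic Stokeslet. The field $\SL\zeta$ is divergence-free, it is biharmonic off $\Gamma(t)$, and
\begin{equation}\label{eq:single}
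(\nabla\SL\zeta,\nabla v)=\Bigl\la\zeta,\,v\circ X-\int_\Omega v\Bigr\ra\qquad\text{for divergence-free }v\in H^1(\Omega)^d.
\end{equation}
Near the origin $U$ differs from the free-space Stokeslet by a smooth function. We use three classical facts.
\begin{itemize}
\item[(F1)] For $0<\alpha<1$, the field $\SL\zeta$ is continuous and $\|\SL\zeta\|_{C^{1,\alpha}(\Omega^\pm)}\ls\|\zeta\|_{C^\alpha}$ \cite{Lad69,HW08}.
\item[(F2)] The operators $\M(t)\zeta=(\SL(t)\zeta)\circ X$ form a smooth family of classical pseudodifferential operators of order $-1$ \cite{HW08}. Up to a positive Jacobian, the principal symbol is\[
(4|\xi|)^{-1}\bigl(2I-\nu\otimes\nu-\xi\otimes\xi/|\xi|^2\bigr),
\]
where $\nu$ is the normal and $\xi$ the cotangent variable of $\Gamma(t)$. It is positive definite.
\item[(F3)] Let $P(t)$, for $t$ in a compact interval, be a smooth family of matrix-valued classical pseudodifferential operators of order one on $\Sigma$. Suppose all eigenvalues of the principal symbols have positive real part. For smooth $\zeta_*$, the problem $\partial_t\zeta=P\zeta$ for $t\le t_*$, $\zeta(t_*)=\zeta_*$, has a smooth solution, and
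\[
\|\zeta(t)\|_{H^{r+a,p}}\le C(t_*-t)^{-a}\|\zeta_*\|_{H^{r,p}}\qquad(r\in\R,\ a\ge0),
\]
uniformly in $t_*$.
\end{itemize}
Fact (F3) is the parametrix theorem of \cite[Chapter III, \S1]{Tre80}, by which $(t_*-t)^a$ times the solution operator is bounded in the class $S^{-a}_{1,0}$, combined with the $L^p$ boundedness of operators of class $S^0_{1,0}$ \cite[Chapter XI]{Tay81}.

\begin{lemma}[Surface dual problem]\label{lem:surf}
Let $\zeta_*$ be smooth with $\|\zeta_*\|_{H^{-1/8,p}}\le1$. There is a smooth solution of
\[
\partial_t\zeta=\A\M\zeta\quad\text{on }[0,t_{N+1}],\qquad \zeta(t_{N+1})=\zeta_*,
\]
such that, with $z=\SL\zeta$ and $s=t_{N+1}-t$,
\begin{gather*}
\|\zeta\|_{H^{-1/8,p}}+\|z\|_\infty\ls1,\qquad \|z\|_{C^{1,1/2}(\Omega^\pm)}\ls s^{-3/4},\\
\|\zeta\|_\infty+\|\nabla z\|_\infty+\|\partial_tz\|_\infty+\|\rho\,\nabla^2z\|_\infty\ls s^{-1/5},\\
\|\partial_t\zeta\|_{H^{-1/4,p}}\ls s^{-7/8},\qquad \|\partial_t\zeta\|_{H^{-1}}+s\|\partial_t^2\zeta\|_{H^{-1}}\ls s^{-1/8}.
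\end{gather*}
The derivatives of $z$ are taken off $\Gamma(t)$.
\end{lemma}
\begin{proof}
The principal symbol of $\A\M$ is a product of two symmetric positive definite matrices, so its eigenvalues are positive. By (F3), $\|\zeta\|_{H^{r,p}}\ls s^{-r-1/8}$ for $r\ge-1/8$. The last line of the lemma follows from the equation and its time derivative.

We have $H^{3/40,p}(\Sigma)\subset C^{1/50}$ and $H^{5/8,p}(\Sigma)\subset C^{1/2}$. With (F1) this gives the bounds for $\|\zeta\|_\infty$, $\nabla z$ and the H\"older norm. The bound for $\rho\nabla^2z$ is the interior estimate for the biharmonic function $\nabla z$.

By the dual of the trace theorem, $\SL$ maps $H^{3/40-1,p}(\Sigma)$ into $H^{r,p}(\Omega)$ for every $r<3/40+1/p$, hence into $L^\infty(\Omega)$. This bounds $\|z\|_\infty$ and gives $\|\SL\partial_t\zeta\|_\infty\ls\|\zeta\|_{H^{3/40,p}}\ls s^{-1/5}$. Finally,
\[
\partial_tz=\SL\partial_t\zeta-\sum_i\partial_i\SL(\zeta\,\partial_tX_i),
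\]
and (F1) applies to the sum.
\end{proof}

\subsection{Estimates for sums over markers}
For a grid field $w$, let $[w](x,x')$ be the maximum of $|w(y)-w(y')|$ over grid points $y\in B(x,Ch)$ and $y'\in B(x',Ch)$. The fixed constant $C$ is large enough for these balls to contain all stencils used below. This quantity satisfies the triangle inequality. We write $\|\nabla_hw\|_B$ for the $L^2$ norm over the grid points of $B$.

A family of points $(x_j)$, indexed by some of the vertices, is called \emph{regular} if
\[
\sum_{j:\,x_j\in B(x,r)}m_j\ls r^{d-1}\qquad\text{for all }x\in\Omega,\ r\ge h.
\]
By (A1), the points $X(\theta_j,t)$ form a regular family.

\begin{lemma}\label{lem:osc}
For all $x,x'$ we have $[w](x,x')\ls h^{-1/2}\|\nabla_hw\|_2$. If $(x_j)$ is regular and $|x_j'-x_j|\le r$ with $r\ge h$, then
\begin{equation}\label{eq:osc2}
\sum_jm_j[w](x_j,x_j')^2\ls(r^2/h)^{(d-1)/2}\|\nabla_hw\|_2^2.
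\end{equation}
If both $(x_j)$ and $(x'_j)$ are regular, then
\begin{equation}\label{eq:osc1}
\sum_jm_j[w](x_j,x'_j)\ls\Bigl(h+\Bigl(\sum_jm_j|x_j-x_j'|^q\Bigr)^{1/q}\Bigr)^{1/2}\|\nabla_hw\|_2.
\end{equation}
\end{lemma}
\begin{proof}
The discrete Poincar\'e inequality on chains of concentric cubes gives
\begin{equation}\label{eq:chain}
[w](x,x')\ls\sum_\lambda\lambda^{1-d/2}\bigl(\|\nabla_hw\|_{B(x,C\lambda)}+\|\nabla_hw\|_{B(x',C\lambda)}\bigr),
\end{equation}
where $\lambda=2^kh$, $k\ge0$, runs up to $2(h+|x-x'|)$. For $d=2,3$ we have $\sum_\lambda\lambda^{1-d/2}\ls h^{-(d-1)/4}$. This proves the first claim, and shows that
\[
[w](x_j,x_j')^2\ls h^{-(d-1)/2}\|\nabla_hw\|^2_{B(x_j,Cr)}.
\]
Summing and using regularity gives \eqref{eq:osc2}.

Let $w^\sharp(x)^2=\sup_{\lambda\ge h}\lambda^{1-d}\|\nabla_hw\|_{B(x,\lambda)}^2$. From \eqref{eq:chain} we obtain a pointwise inequality of the type used in \cite{Haj96},
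\[
[w](x,x')\ls(h+|x-x'|)^{1/2}\bigl(w^\sharp(x)+w^\sharp(x')\bigr).
\]
For a regular family, Vitali's covering lemma gives $\sum_{w^\sharp(x_j)>a}m_j\ls a^{-2}\|\nabla_hw\|_2^2$. The total mass is bounded, so $\sum_jm_jw^\sharp(x_j)^r\ls\|\nabla_hw\|_2^r$ for every $1\le r<2$. H\"older's inequality with the exponents $2q$ and $(2q)'<2$ gives \eqref{eq:osc1}.
\end{proof}

In the rest of this section, once $n\in\{1,\dots,N\}$ is fixed, we abbreviate
\[
e=e^{n-1},\qquad Y_j=Y_j^{n-1},\qquad X_j=X(\theta_j,t_{n-1}),\qquad w=w^n.
\]
Since $u$ is Lipschitz continuous and $\dt X^n=u^n\circ X^n+O(\tau)$,
\begin{equation}\label{eq:kin0}
\dt e_j^n=Jw(Y_j)+O(h+|e_j|).
\end{equation}

\begin{lemma}\label{lem:markers}
Let $1\le n\le N$ and $R=h^{1/2}L$.
\begin{itemize}
\item[(a)] We have $\|e\|_\infty\le R$. For $r\ge h$, the oscillation $O_k(r)=\max\{|e_j-e_k|:\dist(\theta_j,\theta_k)\le r\}$ satisfies $\sum_km_kO_k(r)^2\ls r^2L\|\nabla e\|_2^2$.
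\item[(b)] There is a set $\G$ of vertices such that $(Y_j)_{j\in\G}$ is regular, $|\nabla e|\ls1$ on $\supp\psi_j$ for $j\in\G$, and $\sum_{j\notin\G}m_j\ls\|\nabla e\|_2^2$.
\item[(c)] For any fixed $C$, the numbers $S_k^n=\max\{|\dt e_j^n|:\dist(\theta_j,\theta_k)\le CR\}$ satisfy $\sum_km_k(S_k^n)^2\ls L^2(h+\|w^n\|_{H^1}^2)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The discrete Sobolev inequality \cite[\S4.9]{BS08}, scaled to a ball, gives
\[
O_k(r)^2\ls L\,r^{3-d}\int_{B(\theta_k,Cr)}|\nabla e|^2.
\]
Sum over $k$. On the whole of $\Sigma$, the same inequality and \eqref{eq:H} give $\|e\|_\infty\ls\|e\|_1+L^{1/2}\|\nabla e\|_2\ls h^{1/2}L^{3/4}$.

(b) As in the Lipschitz truncation of \cite{AF84}, let $j\in\G$ if the mean of $|\nabla e|^2$ over $B(\theta_j,r)$ is at most $c_0^2$ for all $r\ge h$. Vitali's lemma bounds the mass of the other vertices by $Cc_0^{-2}\|\nabla e\|_2^2$. For $j,k\in\G$, an inverse estimate and a chain of Poincar\'e inequalities give $|\nabla e|\le Cc_0$ on $\supp\psi_j$ and $|e_j-e_k|\le Cc_0\dist(\theta_j,\theta_k)$. For a small fixed $c_0$, (A1) then implies that the distance of $Y_j$ and $Y_k$ in $\Omega$ is at least $c\dist(\theta_j,\theta_k)$. So the family is regular.

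(c) Let $j=j(k)$ realize the maximum. By (a), $|Y_j-X_k|\ls R$. By \eqref{eq:kin0},
\[
S_k^n\ls R+[w](X_k,Y_{j(k)})+\min_{\supp\psi_k}|\gamma^nw|.
\]
Apply \eqref{eq:osc2} with $r=CR$, and \eqref{eq:trace}.
\end{proof}

\subsection{Time derivative of the membrane error}
We want to replace $\dt e^n$ by the trace $\gamma^nw^n$. The markers outside $\G$ have mass $O(\|\nabla e\|_2^2)$, and for $d=3$ their velocity error can be as large as $h^{-1/2}\|\nabla_hw\|_2$. A direct estimate would lead to the quadratic term $\E_n^2/h$ in the Gronwall argument. We avoid this by subtracting a small correction from $e$, averaged over many scales.

\begin{lemma}[Derivative trick]\label{lem:kin}
There are $G^0=0,G^1,\dots,G^N\in S_h^d$ with
\begin{equation}\label{eq:G}
\|G^n\|_{H^{1/4,q}}\ls h^{1/50}\E_n
\end{equation}
such that $\xi^n=\dt e^n-\dt G^n-\gamma^nw^n$ satisfies, for $1\le n\le N$,
\begin{equation}\label{eq:xi}
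\|\xi^n\|_1\ls\E_n+\E_n^{1/2}\|w^n\|_{H^1}+\tau h^{-1/2}L^2\|w^n\|_{H^1}^2.
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: the correction.} Let $\mathcal D$ be the set of dyadic numbers in $[h^{9/20},h^{2/5}]$. Its cardinality is comparable to $L$. Let $P_\lambda f(\theta)$ be the mean of $f$ over $B(\theta,\lambda)$, and put
\[
a_j^{\lambda,n}=e_j^n-P_\lambda e^n(\theta_j),\qquad g(a)=\chi_0(|a|/\sqrt h)\,a,\qquad
G^n=\frac1{\#\mathcal D}\sum_{\lambda\in\mathcal D}\sum_jg(a_j^{\lambda,n})\psi_j.
\]
We have $|Dg|\ls1$ and $|D^2g|\ls h^{-1/2}$. At any time level $0\le n\le N$,
\[
Q_\lambda(\theta):=\lambda^{1-d}\sum_{\theta_j\in B(\theta,\lambda)}m_j|a_j^{\lambda,n}|^2\ls\inf_{c\in\R^d}\lambda^{1-d}\int_{B(\theta,3\lambda)}|e^n-c|^2 .
\]
We claim that
\begin{equation}\label{eq:square}
\sum_jm_j|a_j^{\lambda,n}|^2\ls\lambda^2\|\nabla e^n\|_2^2,\qquad \sum_{\lambda\in\mathcal D}Q_\lambda(\theta)\ls\|\nabla e^n\|_2^2\quad(\theta\in\Sigma).
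\end{equation}
The first bound follows from Poincar\'e's inequality and integration in $\theta$. For $d=2$, the second follows from $Q_\lambda\ls\lambda\|\nabla e^n\|_2^2$. For $d=3$, let $c_\mu$ be the $L^2$ norm of $\nabla e^n$ on $B(\theta,3\mu)\setminus B(\theta,3\mu/2)$, with $\mu$ dyadic. The Sobolev--Poincar\'e inequality gives
\[
Q_\lambda^{1/2}\ls\lambda^{-1}\int_{B(\theta,3\lambda)}|\nabla e^n|\ls\sum_{\mu\le\lambda}(\mu/\lambda)c_\mu,
\]
and Young's inequality for sequences proves the claim.

Since $|g(a)|^q\le h^{q/2-1}|a|^2$ and $\E_n\ge h$, \eqref{eq:square} gives
\[
\|G^n\|_q^q\ls h^{q/2-1/5}\E_n\le h^{4/5-q/2}\E_n^q,\qquad\text{so}\qquad\|G^n\|_q\ls h^{7/25}\E_n .
\]
The inverse estimate from $L^q$ to $H^{1/4,q}$ costs $h^{-1/4}$. This proves \eqref{eq:G}.

\emph{Step 2: three sums.} Fix $n$. Write $a_j=a_j^{\lambda,n-1}$, $v=\gamma^nw$ and $\mathcal K=\E_n+\E_n^{1/2}\|w\|_{H^1}$. By \eqref{eq:kin0},
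\[
D_j:=\max_{\supp\psi_j}|\dt e_j^n-v|\ls h+|e_j|+[w](Y_j,X_j).
\]
We show that
\begin{equation}\label{eq:three}
\sum_{j\in\G}m_jD_j\ls\mathcal K,\qquad \sum_jm_jD_j\ls L^{1/4}\mathcal K,\qquad \sum_{|a_j|\le2\sqrt h}m_jD_j\ls\mathcal K .
\end{equation}
The first bound follows from \eqref{eq:osc1} and Lemma \ref{lem:markers}(b). For the second, the first claim of Lemma \ref{lem:osc} and \eqref{eq:H} give
\[
\sum_{j\notin\G}m_j[w](Y_j,X_j)\ls h^{-1/2}\|\nabla e\|_2^2\|\nabla_hw\|_2\le L^{1/4}\E_n^{1/2}\|\nabla_hw\|_2.
\]
For the third, let $Z_j=X_j+P_\lambda e(\theta_j)$. The Lipschitz constant of $P_\lambda e$ is at most $C\|e\|_\infty/\lambda\le Ch^{1/20}L$, so $(Z_j)$ is regular. Also $\sum_jm_j|Z_j-X_j|^q\ls\|e\|_q^q$. Hence $\sum_jm_j[w](Z_j,X_j)\ls\mathcal K$ by \eqref{eq:osc1}. Since $Y_j-Z_j=a_j$, the Cauchy--Schwarz inequality and \eqref{eq:osc2} with $r=2\sqrt h$ give
\[
\sum_{j\notin\G,\ |a_j|\le2\sqrt h}m_j[w](Z_j,Y_j)\ls\|\nabla e\|_2\|\nabla_hw\|_2\le\mathcal K.
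\]
Together with the first bound, this proves the third.

\emph{Step 3: the residual.} Put $k=\dt e^n-v$, so that $\|k\|_1\ls L^{1/4}\mathcal K$ by \eqref{eq:three}. For $\theta\in\supp\psi_j$, Taylor's formula gives
\begin{align*}
\dt\bigl(e_j^n-g(a_j^{\lambda,n})\bigr)-v(\theta)
&=(I-Dg(a_j))\bigl(\dt e_j^n-v(\theta)\bigr)+Dg(a_j)\bigl(P_\lambda v(\theta_j)-v(\theta)\bigr)\\
&\quad+Dg(a_j)P_\lambda k(\theta_j)+O\bigl(\tau h^{-1/2}|\dt a_j^{\lambda,n}|^2\bigr).
\end{align*}
We obtain $\xi^n(\theta)$ by multiplying by $\psi_j(\theta)$, summing over $j$ and averaging over $\lambda$. We estimate the four contributions in $L^1$.

The first term vanishes unless $|a_j|\le2\sqrt h$, so \eqref{eq:three} bounds it by $C\mathcal K$.

The second and third terms vanish unless $|a_j|>\sqrt h$. By \eqref{eq:square} and \eqref{eq:H}, these vertices have mass at most $Ch^{4/5}L^{1/2}$. By H\"older's inequality and \eqref{eq:trace}, the second term contributes at most $C(h^{4/5}L^{1/2})^{3/4}\|v\|_4\ls h^{1/2}\|w\|_{H^1}\le\mathcal K$.

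For the third term we use the average over $\lambda$:
\[
\frac1{\#\mathcal D}\sum_\lambda\sum_{|a_j|>\sqrt h}m_j|P_\lambda k(\theta_j)|
\ls\frac1{hL}\int_\Sigma|k|\sum_\lambda Q_\lambda
\ls\frac{\|\nabla e\|_2^2}{hL}\,\|k\|_1\ls\mathcal K .
\]

Finally, $\sum_jm_j|\dt a_j^{\lambda,n}|^2\ls\|\dt e^n\|_2^2\ls L^2(h+\|w\|_{H^1}^2)$ by Lemma \ref{lem:markers}(c). This gives the last term of \eqref{eq:xi}, and a further term $\tau h^{1/2}L^2\ls h$.
\end{proof}

\subsection{Test functions adapted to the markers}
The elastic term in \eqref{eq:dweak} involves differences of $Jz_h$ at neighbouring markers. They are accurate when $z_h$ is nearly affine on the stencils.

\begin{lemma}\label{lem:grad}
There is a constant $C_1$ with the following property. Let $1\le n\le N$ and $\epsilon_j=(h+|e_j|)^{1/2}$. Let $z_h$ be a grid field and $z$ a $C^{1,1/2}$ field in a tube around $\Gamma(t_n)$, with $\|\nabla_hz_h\|_\infty+\|z\|_{C^{1,1/2}}\ls M$. Suppose that for every $j$ there is a matrix $A_j$ such that
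\begin{equation}\label{eq:Aj}
|\nabla_hz_h-A_j|\ls M\epsilon_j\ \text{ in }B(Y_j,C_1h),\qquad |(A_j-\nabla z(X_j^n))\mathsf t|\ls M\epsilon_j
\end{equation}
for all unit vectors $\mathsf t$ tangent to $\Gamma(t_n)$ at $X_j^n=X(\theta_j,t_n)$. Then
\[
\|\nabla(J^nz_h-z\circ X^n)\|_2\ls M\E_n^{1/2}.
\]
\end{lemma}
\begin{proof}
Consider an element with a vertex $j$, and let $\beta$ be the maximum of $|\nabla e|$ on it. We show that the gradient in question is at most $CM(\beta+\epsilon_j)$ there. Squaring and integrating then proves the lemma.

We always have $|Jz_h(x)-Jz_h(x')|\ls M(h+|x-x'|)$, which suffices if $\beta\ge1$. If $\beta<1$, the stencils of all markers of the element lie in $B(Y_j,C_1h)$ for a suitable $C_1$. As $J$ is exact for affine functions, any other vertex $k$ satisfies
\[
Jz_h(Y_k)-Jz_h(Y_j)=A_j(Y_k-Y_j)+O(Mh\epsilon_j).
\]
Here $|A_j|\ls M$ and $Y_k-Y_j=X_k^n-X_j^n+O(h\beta+h\tau)$, and $X_k^n-X_j^n$ is tangent up to $O(h^2)$. By \eqref{eq:Aj}, the right-hand side equals $z(X_k^n)-z(X_j^n)+O(Mh(\beta+\epsilon_j))$. It remains to add $|\nabla(I_h-I)(z\circ X^n)|\ls Mh^{1/2}$.
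\end{proof}

The fields $u$ and $\SL\zeta$ violate \eqref{eq:Aj} because of their kink. We remove the kink in a layer that follows the markers. Let $\ell=h^{2/3}$ and $C_0=C_1+4$.

\begin{lemma}[The layer]\label{lem:cutoff}
There is a smooth function $\chi:\Omega\times[0,t_N]\to[0,1]$ with the following properties.
\begin{itemize}
\item[(a)] We have $\chi=0$ where $|\rho|\le h$, $\chi=1$ where $|\rho|\ge2\ell$, and $|\nabla_{x,t}^k\chi|\ls|\rho|^{-k}$ for $k=1,2$.
\item[(b)] For all $j$ and $1\le n\le N$, on the ball $B(Y_j^{n-1},C_0h)$ at time $t_n$, either $\chi=0$, or else $\chi=\chi_0(\rho/\ell)$ and $|\rho|\ge\ell/2$.
\item[(c)] Fix $C$, and let $\Lambda_n$ be $h^d$ times the number of grid points within distance $Ch$ of $\supp(1-\chi^n)$. Then
\begin{equation}\label{eq:layer}
\tau\sum_{n=1}^Ns_n^{-2/5}\Lambda_n\ls h+\tau\sum_{n=1}^Ns_n^{-2/5}\E_n .
\end{equation}
\end{itemize}
\end{lemma}
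\begin{proof}
Take a smooth partition of unity $(\alpha_i)$ on $\Omega\times\R$ with bounded overlap, supports of diameter at most $C\ell$, and $|\nabla_{x,t}^k\alpha_i|\ls\ell^{-k}$. For $1\le l\le N$, call the pair $(j,l)$ \emph{attached} to $i$ if $B(Y_j^{l-1},C_0h)\times\{t_l\}$ meets $\supp\alpha_i$. With $\max\emptyset=0$, define
\[
\varepsilon_i=\min\Bigl\{\ell,\ C_0h+\max_{(j,l)\text{ attached to }i}|\rho(Y_j^{l-1},t_l)|\Bigr\},\qquad \chi=\sum_i\alpha_i\,\chi_0(\rho/\varepsilon_i).
\]
Property (a) holds because $h\le\varepsilon_i\le\ell$. If $C_0h+|\rho(Y_j^{n-1},t_n)|\le\ell$, then $|\rho|\le\varepsilon_i$ on the ball in (b) for every $i$ to which $(j,n)$ is attached, and so $\chi=0$ there. Otherwise all these $\varepsilon_i$ equal $\ell$, and $|\rho|\ge\ell-2C_0h$ on the ball. This proves (b).

For (c), let $x\in\supp(1-\chi^n)$. For some $i$ we have $(x,t_n)\in\supp\alpha_i$ and $|\rho(x,t_n)|\le2\varepsilon_i$. Choose $k$ such that $X_k^n$ is within $Ch$ of the projection of $x$ onto $\Gamma(t_n)$. Let $\Theta_k^n=\tau\sum_lS_k^l$, where the sum is over $1\le l\le N-1$ with $|t_l-t_n|\le C\ell$. We claim that
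\begin{equation}\label{eq:width}
\varepsilon_i\ls h+|e_k|+\Theta_k^n+O_k(C\ell)+\ell^{-1}O_k(CR)^2,
\end{equation}
where $e$ and $O_k$ refer to the time level $n-1$.

The claim is clear if no pair is attached to $i$. Otherwise let $(j,l)$ realize the maximum, and put $b=|e_j^{l-1}|\le R$. Then $\varepsilon_i\ls h+\min\{\ell,b\}$. Moreover $|t_l-t_n|\ls\ell$, and $Y_j^{l-1}$ is within $C\ell$ of $X_k^n$. Hence $\dist(\theta_j,\theta_k)\ls\ell+b$ and
\[
b\le|e_k|+\Theta_k^n+O_k(C(\ell+b)).
\]
If $b\le\ell$, this gives \eqref{eq:width}. If $b>\ell$, it gives $\ell\le|e_k|+\Theta_k^n+O_k(CR)$. Then either $\ell\le2(|e_k|+\Theta_k^n)$ or $\ell\le4\ell^{-1}O_k(CR)^2$, and \eqref{eq:width} follows again.

Thus $\Lambda_n$ is bounded by a constant times the $m_k$-weighted sum of the right-hand side of \eqref{eq:width}. By Lemma \ref{lem:markers}(a) and \eqref{eq:H}, the last two terms contribute at most $C(\ell h^{1/2}L+\ell^{-1}h^2L^4)\ls h$. Therefore
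\[
\Lambda_n\ls\E_n+\omega_n,\qquad \omega_n^2=\sum_km_k(\Theta_k^n)^2.
\]
By Young's convolution inequality, Lemma \ref{lem:markers}(c) and \eqref{eq:H}, we have $\tau\sum_n\omega_n^2\ls\ell^2L^2\E_{N-1}\ls h^2$. Since $\tau\sum_ns_n^{-4/5}\ls1$, the Cauchy--Schwarz inequality gives \eqref{eq:layer}.
\end{proof}

\begin{lemma}[Removal of the kink]\label{lem:test}
Let $z$ be a divergence-free field on $\Omega\times[0,t_N]$. For $1\le n\le N$, suppose that its $W^{1,\infty}$ norm on $\Omega\times[t_{n-1},t_n]$ is at most $M_0^n$, and that $\|z^n\|_{C^{1,1/2}(\Omega^\pm(t_n))}\le M_1^n$. Then there are $z_h^0,\dots,z_h^N\in V_h$ such that, for $1\le n\le N$,
\begin{gather}
\|z_h^n\|_\infty\ls\|z^n\|_\infty,\qquad \|\nabla_hz_h^n\|_\infty+\|\dt z_h^n\|_\infty+\ell^{-1}\|z_h^n-\Pi z^n\|_\infty\ls M_0^n,\label{eq:t1}\\
\|\nabla(J^nz_h^n-z^n\circ X^n)\|_2\ls M_1^n\E_n^{1/2},\label{eq:t2}
\end{gather}
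and $z_h^n=\Pi z^n$ at distance more than $Ch$ from $\supp(1-\chi^n)$.
\end{lemma}
\begin{proof}
\emph{Step 1: construction.} For a smooth map $\Phi$, put $\Phi^*f=\adj(\nabla\Phi)\,f\circ\Phi$. This is the pullback of the flux form of $f$. It maps continuous divergence-free fields to divergence-free fields, by the Piola identity and mollification of $f$. The map $\Phi$ need not be invertible.

In a tube around $\Gamma(t)$, we extend $z|_{\Omega^-}$ by a reflection of Hestenes type \cite{Hes41}. Let $\Psi_k(x)=x-(1+k)\rho\nabla\rho$ and
\[
z^{\rm s}=z\quad(\rho\le0),\qquad z^{\rm s}=6\Psi_1^*z-8\Psi_2^*z+3\Psi_3^*z\quad(\rho>0).
\]
In normal coordinates the flux form is $\alpha(\rho)+d\rho\wedge\beta(\rho)$, and $\Psi_k^*$ turns it into $\alpha(-k\rho)-k\,d\rho\wedge\beta(-k\rho)$. Since $6(-1)^m-8(-2)^m+3(-3)^m=1$ for $m=0,1,2$, values and first derivatives match at $\rho=0$. So $z^{\rm s}$ is divergence-free, its Lipschitz norm is at most $CM_0^n$, and at time $t_n$ its $C^{1,1/2}$ norm across $\Gamma(t_n)$ is at most $CM_1^n$.

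The kink $f=z-z^{\rm s}$ vanishes for $\rho\le0$, so $|f|\ls M_0^n|\rho|$. Define
\[
\Phi(x,t)=x-(1-\chi)\rho\nabla\rho,\qquad z^\flat=z^{\rm s}+\Phi^*f\ \text{ in the tube},\qquad z_h^n=\Pi z^\flat(\cdot,t_n).
\]
The map $\Phi$ replaces the normal coordinate $\rho$ by $\chi\rho$. Hence $z^\flat=z$ outside $\supp(1-\chi)$, and we extend $z^\flat$ by $z$. Also $z^\flat=z^{\rm s}$ where $\chi=0$. The field $z^\flat$ is divergence-free, so $z_h^n\in V_h$.

Lemma \ref{lem:cutoff}(a) gives $|\nabla_{x,t}\Phi|\ls1$ and $|\nabla_{x,t}\nabla\Phi|\ls1/|\rho|$. Together with $|f\circ\Phi|\ls M_0^n|\rho|$, this shows that $z^\flat$ is Lipschitz continuous in $(x,t)$ with constant $CM_0^n$. Moreover $|z^\flat|\ls\|z(\cdot,t)\|_\infty$ and $|z^\flat-z|\ls M_0^n\ell$. This proves \eqref{eq:t1}.

\emph{Step 2: verification of \eqref{eq:Aj}.} We work at time $t_n$ with $M=M_1^n$. The argument of Step 1 also gives $\|\nabla_hz_h^n\|_\infty\ls M$. We apply Lemma \ref{lem:grad} to $z_h^n$ and $z^{\rm s}$, with $A_j=\nabla z^\flat(Y_j)$. Let $B=B(Y_j,C_0h)$. On $B(Y_j,C_1h)$, the entries of $\nabla_hz_h^n$ are means of those of $\nabla z^\flat$ over subsets of $B$. Note that $|Y_j-X_j^n|\ls\epsilon_j^2$.

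If $\chi=0$ on $B$, or if $B\subset\Omega^-$, then $z^\flat=z^{\rm s}$ on $B$ and \eqref{eq:Aj} follows from the H\"older bound.

By Lemma \ref{lem:cutoff}(b), in the remaining case $\chi=\chi_0(\rho/\ell)$ and $\rho\ge\ell/2$ on $B$. In particular $\ell\ls\epsilon_j^2$. On $B$ we have $|\nabla^k\Phi|\ls\ell^{1-k}$ for $k=1,2,3$, and $\Phi$ is the identity where $\rho\ge2\ell$. With $\nabla f$ denoting the gradient on the closure of $\Omega^+$,
\begin{equation}\label{eq:pull}
\partial_{\mathsf t}(\Phi^*f)=(\partial_{\mathsf t}\adj\nabla\Phi)\,f\circ\Phi+\adj(\nabla\Phi)\,(\nabla f\circ\Phi)\,\partial_{\mathsf t}\Phi
\end{equation}
for every fixed unit vector $\mathsf t$. The oscillation of this expression on $B$ is at most $CM(h/\ell+h^{1/2})$. Since $h/\ell=\ell^{1/2}\ls\epsilon_j$, the first condition in \eqref{eq:Aj} holds.

Now let $\mathsf t$ be tangent at $X_j^n$, and evaluate at $Y_j$. Then $|\partial_{\mathsf t}\rho|\ls\epsilon_j^2$. Hence
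\[
|\partial_{\mathsf t}\nabla\Phi|\ls\epsilon_j^2/\ell,\qquad \partial_{\mathsf t}\Phi=\mathsf t+O(\epsilon_j^2).
\]
The first term in \eqref{eq:pull} vanishes unless $\rho\le2\ell$, so it is $O(M\epsilon_j^2)$. Since $f=0$ on $\Gamma(t_n)$, we have $\nabla f(X_j^n)\mathsf t=0$. Since also $|\Phi(Y_j)-X_j^n|\ls\epsilon_j^2$, the second term is $O(M\epsilon_j)$. This gives the second condition in \eqref{eq:Aj}, and \eqref{eq:t2} follows.
\end{proof}

\section{Proof of the main result}

\subsection{Error equations and consistency errors}
Test \eqref{eq:weak} at time $t_n$ with $\I z_h$, where $z_h\in V_h$, and use \eqref{eq:avg}. Subtracting the result from \eqref{eq:dweak} and using \eqref{eq:F}, we obtain the error equation
\begin{equation}\label{eq:err}
(\dt w^n,z_h)_h+(\nabla_hw^n,\nabla_hz_h)_h+\mathcal C^n(z_h)+\mathcal B^n(z_h)=-(\eta_0^n,z_h)_h-(\eta_1^n,\nabla_hz_h)_h .
\end{equation}
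The convective and elastic terms are
\begin{align*}
\mathcal C^n(z_h)&=\bigl(N_h(u_h^{n-1},w^n)+N_h(w^{n-1},\Pi u^n),z_h\bigr)_h,\\
\mathcal B^n(z_h)&=\la T^{n'}+\eta_2^n,\nabla J^nz_h\ra+\la F^n,\gamma^nz_h-J^nz_h\ra,
\end{align*}
where $T^k=\sigma_h(\nabla Y^k)-\sigma_h(\nabla I_hX^k)$. The defects are
\begin{align*}
\eta_0^n&=\dt\Pi u^n+N_h(\Pi u^{n-1},\Pi u^n)-\overline{(\partial_tu+u\cdot\nabla u)^n},\\
\eta_1^n&=\nabla_h\Pi u^n-\overline{\nabla u^n},\qquad \eta_2^n=\sigma_h(\nabla I_hX^{n'})-\sigma(\nabla X^n).
\end{align*}
Since $u$ is Lipschitz continuous in space and time, $\eta_0^n$ and $\eta_1^n$ are bounded. By (A1) and $\tau\ls h$, they are $O(h)$ at distance more than $Ch$ from $\Gamma(t_n)$. Since $X$ is smooth and $\mu_h,B_h$ do not depend on time, $\eta_2^n$ and its difference quotient (for $n\ge2$) are $O(h)$. Thus
\begin{equation}\label{eq:defects}
\|\eta_i^n\|_1+\|\eta_i^n\|_2^2\ls h\quad(i=0,1),\qquad \|\eta_2^n\|_\infty+\|\dt\eta_2^n\|_\infty\ls h.
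\end{equation}

If $\|z_h\|_\infty+\|\nabla_hz_h\|_\infty\ls M$, then \eqref{eq:conv}, \eqref{eq:defects} and $u_h^{n-1}=\Pi u^{n-1}+w^{n-1}$ give
\begin{equation}\label{eq:lip}
|\mathcal C^n(z_h)|+\|\gamma^nz_h-J^nz_h\|_1+|(\eta_0^n,z_h)_h|+|(\eta_1^n,\nabla_hz_h)_h|\ls M\E_n.
\end{equation}
Here we used that $\gamma^nz_h-J^nz_h$ is pointwise bounded by $CM\sum_j(h+|e_j^{n-1}|)\psi_j$.

\begin{lemma}[Linearized error equation]\label{lem:lin}
Let $z_h\in V_h$ and $b\in C^1(\Sigma)^d$ satisfy
\[
\|z_h\|_\infty+\|\nabla_hz_h\|_\infty+\|\nabla b\|_\infty\ls M,\qquad \|\nabla(J^nz_h-b)\|_2\ls M\E_n^{1/2}.
\]
Then
\[
\bigl|(\dt w^n,z_h)_h+(\nabla_hw^n,\nabla_hz_h)_h+\la e^{n'},\A(t_n)b\ra\bigr|\ls M\E_n.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:err} and \eqref{eq:lip}, only $\la T^{n'}+\eta_2^n,\nabla J^nz_h\ra$ has to be considered. As $\|T^{n'}+\eta_2^n\|_2\ls\E_n^{1/2}$, we may replace $J^nz_h$ by $b$ at the cost $CM\E_n$. By (A2),
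\[
T^{n'}+\eta_2^n=D^2W(\nabla X^n)\nabla e^{n'}+O\bigl(h+|\nabla e^{n'}|^2\bigr).
\]
The remainder is $O(\E_n)$ in $L^1$, and $\|\nabla b\|_\infty\ls M$.
\end{proof}

\subsection{Stability bound}
\begin{proposition}\label{prop:stab}
There are positive constants $C_*$, $c_1$ and $\bar h$, independent of $N$, with the following property. Let $h\le\bar h$, $\tau\le C_\tau h$ and $t_N\le T$, and assume \eqref{eq:H}. If $n'=n$, assume that $W$ is convex. If $n'=n-1$, assume that $\tau h^{-d}\E_{N-1}\le c_1$. Then $\E_N\le C_*h$.
\end{proposition}
\begin{proof}
All sums over $n$ run from $1$ to $N$. We bound each part of \eqref{eq:E} by a multiple of
\[
\F_N=h+h^{1/50}\E_N+\tau\sum_ns_n^{-79/80}\E_n.
\]
We use repeatedly that $s_n\ge\tau$ and that $s_n^{-a}\ls s_n^{-79/80}$ for $0\le a\le79/80$. By \eqref{eq:xi}, Young's inequality and $\tau^{4/5}h^{-1/2}L^2\ls h^{1/50}$, we have for every fixed $\epsilon>0$
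\begin{equation}\label{eq:xisum}
\tau\sum_ns_n^{-1/5}\|\xi^n\|_1\le\epsilon\,\tau\sum_n\|w^n\|_{H^1}^2+C_\epsilon\F_N .
\end{equation}

\emph{(A) Error bounds in the energy norm.} Apply Lemma \ref{lem:test} to $z=u$, and call the resulting grid fields $\tilde u^n$. Put $v^n=\Pi u^n-\tilde u^n$. Then
\[
\|v^n\|_\infty\ls\ell,\qquad \|\nabla_hv^n\|_\infty+\|\dt v^n\|_\infty\ls1,\qquad \|\nabla_hv^n\|_2^2\ls\Lambda_n.
\]
We test \eqref{eq:err} with $z_h=w^n+v^n=u_h^n-\tilde u^n$, multiply by $\tau$ and sum.

For the time derivative, $(\dt w^n,w^n)_h\ge\frac12\dt\|w^n\|_2^2$, and summation by parts gives
\[
\Bigl|\tau\sum_n(\dt w^n,v^n)_h\Bigr|\ls\ell\|w^N\|_1+\tau\sum_n\|w^{n-1}\|_1\ls\F_N.
\]
The viscous term is at least $\frac12\|\nabla_hw^n\|_2^2-C\Lambda_n$, and $\tau\sum_n\Lambda_n\ls\F_N$ by \eqref{eq:layer}. By \eqref{eq:conv},
\[
|\mathcal C^n(w^n)|=|(N_h(w^{n-1},w^n),\Pi u^n)_h|\ls\E_n.
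\]
The defects tested with $w^n$ are at most $Ch^{1/2}\|w^n\|_{H^1}$. The convective term and the defects tested with $v^n$ are covered by \eqref{eq:lip}.

We turn to $\mathcal B^n$. Since $\dt Y^n=J^nu_h^n$,
\[
J^nz_h=\dt e^n-(J^n\tilde u^n-\dt I_hX^n).
\]
By \eqref{eq:t2} and $u^n\circ X^n=(\partial_tX)^n$, the gradient of the bracket is $O(\E_n^{1/2})$ in $L^2$. By \eqref{eq:kin0}, Lemma \ref{lem:kin}, and \eqref{eq:lip} for $v^n$,
\[
\|\gamma^nz_h-J^nz_h+\dt G^n+\xi^n\|_1\ls\E_n.
\]
Consequently
\[
\mathcal B^n(z_h)=\la T^{n'},\nabla\dt e^n\ra+\la\eta_2^n,\nabla\dt e^n\ra-\la F^n,\dt G^n\ra-\la F^n,\xi^n\ra+O(\E_n).
\]
In the second and third terms we move the time difference onto $\eta_2^n$ and $F^n$. By \eqref{eq:defects} and \eqref{eq:G}, their sums are $O(h\E_N^{1/2}+h^{1/50}\E_N)=O(\F_N)$. The fourth term is covered by \eqref{eq:xisum}.

For the first term, put $H^n=\int_\Sigma\mathcal R_h(\nabla I_hX^n,\nabla e^n)$. By (A2), $H^n\ge c\|\nabla e^n\|_2^2$ for small $h$, with a possibly smaller $c$. Moreover
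\[
\partial_Q\mathcal R_h(\nabla I_hX^k,\nabla e^k)=T^k,\qquad|\partial_P\mathcal R_h(P,Q)|\ls|Q|^2,\qquad|\partial_Q^2\mathcal R_h|\ls1.
\]
Using convexity in $Q$ if $n'=n$, and Taylor's formula if $n'=n-1$, we get
\begin{equation}\label{eq:relen}
\la T^{n'},\nabla\dt e^n\ra\ge\dt H^n-C\E_n-C(n-n')\,\tau\|\nabla\dt e^n\|_2^2 .
\end{equation}

To handle the last term, write $\dt e^n=J^nw^n+(J^n\Pi u^n-\dt I_hX^n)$. The gradient of the bracket is $O(1)$ in $L^2$. On an element with a vertex $j\in\G$ we have $|\nabla J^nw^n|^2\ls h^{-d}\|\nabla_hw^n\|_{B(Y_j^{n-1},Ch)}^2$. By regularity, these elements contribute at most $Ch^{-1}\|\nabla_hw^n\|_2^2$. The other elements have total measure $O(\|\nabla e^{n-1}\|_2^2)$, and on them $|\nabla J^nw^n|\ls(1+|\nabla e^{n-1}|)h^{-d/2}\|\nabla_hw^n\|_2$. Hence
\[
\tau\|\nabla\dt e^n\|_2^2\ls h+\tau h^{-d}\E_{n-1}\|\nabla_hw^n\|_2^2 .
\]
If $c_1$ is small, the viscous term absorbs the last summand.

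We collect these bounds, choose $\epsilon$ small in \eqref{eq:xisum}, and use $\tau\sum_n\|w^n\|_2^2\ls\F_N$. This yields
\begin{equation}\label{eq:A}
\|w^N\|_2^2+\|\nabla e^N\|_2^2+\tau\sum_n\|w^n\|_{H^1}^2\ls\F_N.
\end{equation}

\emph{(B) Error bounds for the velocity.} Let $f$ be a grid field with $\|f\|_p=1$, and put
\[
z_h^n=(I-\tau\Delta_h)^{-(N+1-n)}\mathbb P_hf\in V_h,\qquad 1\le n\le N+1.
\]
Since $z_h^n-z_h^{n+1}=\tau\Delta_hz_h^n$ and $w^0=0$,
\[
(w^N,f)_h=\tau\sum_n\bigl[(\dt w^n,z_h^n)_h+(\nabla_hw^n,\nabla_hz_h^n)_h\bigr].
\]
By Lemma \ref{lem:bulk}, $|z_h^n|_*\ls M:=s_n^{-79/80}$. By \eqref{eq:star}, Lemma \ref{lem:grad} applies with $z=\I z_h^n$ and $A_j=\nabla z(X_j^n)$. So Lemma \ref{lem:lin} applies with $b=\gamma^nz_h^n$. The fractional product estimate \eqref{eq:product} gives $|\la e^{n'},\A(t_n)b\ra|\ls M\E_n$. Taking the supremum over $f$, we obtain
\begin{equation}\label{eq:B}
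\|w^N\|_q\ls\F_N.
\end{equation}

\emph{(C) Error bounds for the membrane.} Let $\zeta$ and $z=\SL\zeta$ be as in Lemma \ref{lem:surf}. Lemma \ref{lem:test} applies with $M_0^n\ls s_n^{-1/5}$ and $M_1^n\ls s_n^{-3/4}$, and provides grid fields $z_h^n$. For $b=z^n\circ X^n=\M(t_n)\zeta^n$ we have $\A(t_n)b=(\partial_t\zeta)^n$. Lemma \ref{lem:lin} therefore gives
\begin{equation}\label{eq:C1}
(\dt w^n,z_h^n)_h+(\nabla_hw^n,\nabla_hz_h^n)_h+\la e^{n'},(\partial_t\zeta)^n\ra=O(s_n^{-3/4}\E_n).
\end{equation}

For the first term, summation by parts, \eqref{eq:t1} and \eqref{eq:B} give
\[
\Bigl|\tau\sum_n(\dt w^n,z_h^n)_h\Bigr|\ls\|w^N\|_1+\tau\sum_ns_n^{-1/5}\|w^{n-1}\|_1\ls\F_N .
\]

For the second term, we compare $\nabla_hz_h^n$ with $\overline{\nabla z^n}$. Their difference is at most $Cs_n^{-1/5}$ everywhere. At the grid points not counted in $\Lambda_n$ we have $z_h^n=\Pi z^n$ on the stencil, and the bound for $\rho\nabla^2z$ improves the estimate to $Cs_n^{-1/5}h/|\rho|$. These points satisfy $|\rho|\ge h$, so
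\[
\|\nabla_hz_h^n-\overline{\nabla z^n}\|_2\ls s_n^{-1/5}(\Lambda_n+h)^{1/2}.
\]
By \eqref{eq:avg} and \eqref{eq:single},
\[
(\nabla_hw^n,\nabla_hz_h^n)_h=\la\zeta^n,\gamma^nw^n\ra+O\Bigl(s_n^{-1/5}\bigl(\|w^n\|_1+(\Lambda_n+h)^{1/2}\|\nabla_hw^n\|_2\bigr)\Bigr).
\]
The sum of these remainders is $O(\F_N)$, by Young's inequality, \eqref{eq:layer} and \eqref{eq:A}.

Now insert $\gamma^nw^n=\dt e^n-\dt G^n-\xi^n$. The terms with $\xi^n$ sum to $O(\F_N)$, by \eqref{eq:xisum} and \eqref{eq:A}. For the correction, summation by parts, Lemma \ref{lem:surf} and \eqref{eq:G} give
\[
\Bigl|\tau\sum_n\la\zeta^n,\dt G^n\ra\Bigr|\ls\Bigl(1+\tau\sum_ns_n^{-7/8}\Bigr)\max_{n\le N}\|G^n\|_{H^{1/4,q}}\ls\F_N.
\]
Summing \eqref{eq:C1}, we have shown that
\begin{equation}\label{eq:C2}
\tau\sum_n\bigl[\la\zeta^n,\dt e^n\ra+\la(\partial_t\zeta)^n,e^{n'}\ra\bigr]=O(\F_N).
\end{equation}

Since $e^0=0$, the left-hand side of \eqref{eq:C2} equals
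\[
\la\zeta^N,e^N\ra+\tau\sum_n\la(\partial_t\zeta)^{n''}-\dt\zeta^n,e^{n-1}\ra+\iota\,\tau\la(\partial_t\zeta)^N,e^N\ra .
\]
Here $(n'',\iota)=(n,0)$ for the explicit force and $(n'',\iota)=(n-1,1)$ for the semi-implicit force. By Lemma \ref{lem:surf},
\[
\|(\partial_t\zeta)^{n''}-\dt\zeta^n\|_{H^{-1}}\ls\tau s_n^{-9/8},\qquad
\|\zeta^N-\zeta_*\|_{H^{-1}}+\tau\|(\partial_t\zeta)^N\|_{H^{-1}}\ls\tau^{7/8}.
\]
Moreover $\tau\sum_ns_n^{-9/8}\ls\tau^{-1/8}$, and $\|e^n\|_{H^1}\ls\E_N+\E_N^{1/2}\ls h^{-1/2}\E_N$. So the left-hand side of \eqref{eq:C2} equals $\la\zeta_*,e^N\ra+O(h^{3/8}\E_N)$. Taking the supremum over $\zeta_*$, we obtain
\begin{equation}\label{eq:C}
\|e^N\|_{H^{1/8,q}}\ls\F_N.
\end{equation}

\emph{(D) Combining the error bounds.} The hypotheses for $N$ imply those for every $1\le m\le N$. So \eqref{eq:A}, \eqref{eq:B} and \eqref{eq:C} hold with $m$ in place of $N$, with the same constants. With $a=79/80$,
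\[
\F_m=h+h^{1/50}\E_m+\tau\sum_{k=1}^m(k\tau)^{-a}\E_{m+1-k}
\]
is nondecreasing in $m$. Hence $\E_m\ls\F_m$, and for small $h$ the term $h^{1/50}\E_m$ is absorbed. For $\mu>0$ let $Z=\max_{1\le m\le N}e^{-\mu t_m}\E_m$. Then
\[
Z\le Ch+CZ\,e^{\mu\tau}\int_0^\infty t^{-a}e^{-\mu t}\,dt\le Ch+C'e^{\mu\tau}\mu^{a-1}Z.
\]
Choose $\mu$ such that $C'e\,\mu^{a-1}\le1/2$, and then $\bar h$ such that $\mu\tau\le1$. It follows that $\E_N\le2Ce^{\mu T}h=:C_*h$.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $C_*\ge1$. Decrease $\bar h$ so that $C_*\le|\log h|^{1/2}$ for $h\le\bar h$. In case (ii), take $c_\tau\le\min\{1,c_1/C_*\}$.

We have $\E_0=h$. If $\E_{N-1}\le C_*h$, then \eqref{eq:H} holds, and in case (ii) also $\tau h^{-d}\E_{N-1}\le c_1$. Proposition \ref{prop:stab} then gives $\E_N\le C_*h$. By induction this bound holds for all $t_N\le T$.

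By (A1),
\[
\|\Pi u^n-u^n\|_\infty+\|\nabla_h(\Pi u^n-u^n)\|_2^2+\|I_hX^n-X^n\|_{W^{1,\infty}}\ls h.
\]
The triangle inequality now gives \eqref{eq:first} and \eqref{eq:half}.
\end{proof}

\begin{remark}
The order $\gamma=1/8$ of the membrane norm is restricted from both sides. Part (B) needs $\gamma>d/p$, so that the singularity of the bulk dual solution in \eqref{eq:product} is integrable. Part (C), through \eqref{eq:layer}, needs $\gamma+(d-1)/p<1/4$. No integer satisfies both conditions.

By the discrete Sobolev inequality, Theorem \ref{thm:main} also gives $\|Y^n-X^n\|_\infty\ls(h|\log h|)^{1/2}$. We do not prove first order in the maximum norm, an estimate for the pressure, or a lower bound for the error.
\end{remark}

\end{document}
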